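\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\HP}{HP}
\DeclareMathOperator{\HC}{HC}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\E}{\mathbb{E}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}

\title{Counting Hamiltonian paths and cycles in expanders}
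\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We count Hamiltonian paths and cycles in regular two-sided expanders of at least polylogarithmic degree, directed or not. We prove an asymptotic expansion whose relative error is smaller than any inverse power of the number $n$ of vertices. Its leading term is a ratio of two determinants, which alone gives the asymptotics when the degree is much larger than $\sqrt n$. We use the expansion to approximate these numbers in randomised polynomial time. The same results hold for permanents.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Our aim is to determine the number of Hamiltonian paths and cycles, up to a factor tending to one, in every regular graph that has a two-sided spectral gap and at least polylogarithmic degree.

For a graph $\Gamma$ on $n$ vertices, write $\HP(\Gamma)$ and $\HC(\Gamma)$ for the numbers of its directed Hamiltonian paths and cycles. In~\cite{Lys}, Lyskov showed that the paths form a Koszul contractad and that the cycles form a Koszul module over it. He deduced two identities that relate a graph to its complement through partitions into paths. They yield generating functions for complete multipartite graphs and for complements of paths and cycles. He also pointed out that they give no efficient way of counting in a general graph. We show that for expanders they do.

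Let us describe the method, for details see Sections~\ref{sec:paths} and~\ref{sec:contour}. Let $A$ be the adjacency matrix of a $d$-regular graph or digraph, let $J$ be the all-ones matrix, and put $M=A/d-J/n$. We apply the two identities with $M$ in the role of the complement. They become Gaussian integrals over about $2n$ variables. The integrands oscillate, so it is not enough to estimate their absolute values. We construct a complex deformation of the contour after which the integrand is almost constant, outside a set whose contribution is negligible.

In~\cite{Kri}, Krivelevich proved that $\HC(\Gamma)=n!(d/n)^ne^{o(n)}$ if all non-trivial eigenvalues are at most $\lambda$ in absolute value, $d/\lambda\geq(\log n)^{1+\varepsilon}$ and $\log d\cdot\log(d/\lambda)\gg\log n$. Estimates of the same precision are known for dense graphs and oriented graphs~\cite{CK,FKS}. Precision $1+o(1)$ has been reached for random graphs~\cite{Jan} and in dense settings. In particular, McCullagh~\cite{McC} gave a determinantal formula for permanents of dense doubly stochastic matrices, and Divoux and Wang~\cite{DW} found the asymptotics of the largest number of Hamiltonian cycles in a tournament. We claim no novelty for the leading term when $d$ is of order $n$. Our first result covers sparse graphs as well. Throughout, $C_0$ is a sufficiently large absolute constant.

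\begin{thm*}[Theorem~\ref{thm:spectral}]
Let $\Gamma$ be a $d$-regular graph on $n\geq3$ vertices with eigenvalues $d=\lambda_1\geq\dots\geq\lambda_n$. Suppose that, for some $\gamma>0$, we have $|\lambda_i|\leq(1-\gamma)d$ for $i\geq2$ and $d\geq(\gamma^{-1}\log n)^{C_0}$. Then
\begin{equation}\label{eq:intro}
\HC(\Gamma)=(n-1)!\Big(\frac dn\Big)^n\prod_{i=2}^n\sqrt{\frac{d-\lambda_i}{d+\lambda_i}}\cdot\exp O\Big(\frac{n}{\gamma^3d^2}\Big).
\end{equation}
\end{thm*}

Approximations of this kind were proposed in physics. Orland, Itzykson and de Dominicis~\cite{OID} obtained the factor $(d/e)^n$ from a formal saddle point, and Higuchi~\cite{Hig} computed the determinantal correction. The order $n/d^2$ of the error in~\eqref{eq:intro} is sharp, see Corollary~\ref{cor:sixth}, so smaller degrees need further terms. In Section~\ref{sec:diagrams} we define these terms $\omega_j(s)$ as explicit finite sums over connected diagrams with $j$ edges. The following is our main theorem.

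\begin{thm*}[Theorem~\ref{thm:main}]
Let $\Gamma$ be a $d$-regular graph or digraph on $n\geq3$ vertices with $\|M\|\leq1-\gamma<1$. Put $\ell=\gamma^{-1}\log n$ and suppose that $d\geq\ell^{C_0}$. Then, uniformly for $1\leq k\leq d^{1/120}$,
\[
\HC(\Gamma)=e^{O(nd^{-k/4})}\,d^n\int_{1-1/\ell}^{1+1/\ell}e^{-ns}s^{n-1}\frac{\det(\Id-M/s)}{\sqrt{\det(\Id-M^TM/s^2)}}\,e^{\omega_1(s)+\dots+\omega_k(s)}\,ds.
\]
Analogous formulas hold for $\HP(\Gamma)$ and for the permanent of $A$.
\end{thm*}

For the largest admissible $k$, the relative error is smaller than any inverse power of $n$. For $d\geq n^{\delta}$, a bounded number of terms gives relative error $o(1)$. An expansion of comparable strength for Eulerian orientations is due to Isaev, McKay and Zhang~\cite{IMZ}. In that problem the integrand is positive near its maximum.

Polynomial-time approximation of $\HC(\Gamma)$ is known for graphs of minimum degree at least $(\frac12+\delta)n$, by Dyer, Frieze and Jerrum~\cite{DFJ}, and for almost all regular graphs of fixed degree~\cite{FJMRW}. We obtain it for every graph covered by the main theorem.

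\begin{thm*}[Theorem~\ref{thm:algorithm}]
Under the same assumptions, let $\exp(-d^{1/120})\leq\varepsilon<1$. Then $\HP(\Gamma)$ and $\HC(\Gamma)$ can be approximated with relative error $\varepsilon$ in randomised time polynomial in $n/\varepsilon$. If $d\geq n^\delta$ for a fixed $\delta>0$, this can be done in deterministic polynomial time.
\end{thm*}

Our method does not cover bounded degrees or bipartite graphs. We make no attempt to optimise the exponents.

\subsection*{Organisation} Section~\ref{sec:paths} turns the weighted form of Lyskov's identities into Gaussian integrals. Section~\ref{sec:contour} evaluates these integrals by deforming the contour. Section~\ref{sec:diagrams} expresses the answer through diagrams and proves the main theorem. Section~\ref{sec:applications} contains the spectral formula, examples and algorithms.

\section{Path polynomials and Hamiltonian cycles}\label{sec:paths}
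In this section, we write the numbers of Hamiltonian paths and cycles as integrals of one polynomial. We then represent this polynomial as a Gaussian expectation and extract its leading factor.

\subsection{Graphs and matrices}
The symbol $\|\cdot\|$ denotes the Euclidean norm of a vector or the operator norm of a matrix, and $|\cdot|_\infty$ denotes the maximum norm. Transposition never includes complex conjugation. All constants in $O(\cdot)$ are absolute. For an $n\times n$ matrix $W$, we put
\[
\HP(W)=\sum_{(v_1,\dots,v_n)}\prod_{i<n}W_{v_iv_{i+1}},\qquad \HC(W)=\sum_{\pi}\prod_vW_{v\pi(v)},
\]
where the sums range over the orderings of $[n]$ and over the $n$-cycles $\pi$.

\begin{defi}
Let $n\geq3$, $0<\gamma\leq1$ and $\ell=\gamma^{-1}\log n$. A doubly stochastic $n\times n$ matrix $P$ is a $(d,\gamma)$-expander if its entries are at most $1/d$, the matrix $M=P-J/n$ satisfies $\|M\|\leq1-\gamma$, and $d\geq\ell^{C_0}$.
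\end{defi}

For a regular digraph we take $P=A/d$, so that $\HC(\Gamma)=d^n\HC(P)$ and $\HP(\Gamma)=d^{n-1}\HP(P)$. We fix a $(d,\gamma)$-expander $P$. Since $n\geq d\geq(\log3)^{C_0}$, the choice of $C_0$ makes $d$ and $\log n$ as large as we need.

For complex $s$ with $|s-1|\leq2/\ell$, put $N=M/s$. Then $|s|\geq1-\gamma/2$ and $\|N\|\leq1-\gamma/2$. We define $R=N(\Id-N)^{-1}$ and
\begin{gather*}
G=\begin{pmatrix}G^{xx}&G^{xy}\\G^{yx}&G^{yy}\end{pmatrix}
=\begin{pmatrix}-NN^T(\Id-NN^T)^{-1}&N(\Id-N^TN)^{-1}\\N^T(\Id-NN^T)^{-1}&-N^TN(\Id-N^TN)^{-1}\end{pmatrix},\\
\Phi(s)=\log\det(\Id-N)-\tfrac12\log\det(\Id-N^TN).
\end{gather*}
Here and below, $\log\det(\Id+X)$ for $\|X\|<1$ means the trace of the logarithmic series.

\begin{lemma}\label{lem:norms}
The matrices $G$ and $R$ have operator norm $O(1/\gamma)$ and entries $O(1/(\gamma d))$. Their rows and columns have Euclidean norm $O(1/(\gamma\sqrt d))$ and $1$-norm $O(\ell)$. Moreover, $\Phi$ and $\Phi'$ are $O(n/(\gamma d))$, and $\Phi''=O(n/(\gamma^2d))$.
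\end{lemma}
\begin{proof}
The entries of $M$ are at most $1/d$ in absolute value, and its rows and columns have Euclidean norm at most $d^{-1/2}$. Let $W$ be a product of $j\geq1$ factors, each equal to $M$ or $M^T$. Then $\|W\|\leq(1-\gamma)^j$, its rows and columns have Euclidean norm at most $d^{-1/2}(1-\gamma)^{j-1}$, and $|W_{uv}|\leq d^{-1}(1-\gamma)^{\max(j-2,0)}$. The matrix $W+J/n$ is doubly stochastic, so the rows and columns of $W$ have $1$-norm at most $\min(2,\sqrt n(1-\gamma)^j)$.

The matrix $R$ and the blocks of $G$ are series of terms $\pm s^{-j}W$ with at most one term for each $j$. Similarly, $\Phi$ is a series of terms $\pm s^{-j}\tr W/j$ with at most two terms for each $j$. Summation gives the bounds. For the $1$-norms, the sum is at most
\[
\sum_{j\leq\ell}2|s|^{-j}+\sqrt n\sum_{j>\ell}e^{-\gamma j/2}=O(\ell).\qedhere
\]
\end{proof}

We fix $L=O(\ell)$ such that these $1$-norms are at most $L$, the Euclidean norms are at most $L/\sqrt d$, and the entries are at most $L/d$ in absolute value. We may assume that $\ell\leq L\leq d^{1/120}$.

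\subsection{Path polynomials}
A \emph{cover} of $[n]$ is a collection of disjoint directed paths and cycles that contains every vertex. One-vertex paths and loops are allowed. We put
\[
\cZ(s,z)=\sum_{\text{covers}}s^{\#\text{paths}}\prod_{\text{cycles }c}(1-z^{|c|})\prod_{\text{arcs }uv}M_{uv}.
\]
The \emph{path polynomial} is $Z(s)=\cZ(s,1)=\sum_Is^{|I|}\prod_{X\in I}\HP(M|_X)$, where $I$ ranges over the set partitions of $[n]$. We also write $Z^0(s)=\cZ(s,0)$.

\begin{prop}\label{prop:identities}
We have
\begin{gather*}
\HP(P)=n^2\int_0^\infty e^{-ns}Z(s)\,ds,\qquad \HC(P)=\HC(M)+\int_0^\infty e^{-ns}Z(s)\frac{ds}s,\\
\per P=n\int_0^\infty e^{-ns}Z^0(s)\,ds.
\end{gather*}
\end{prop}
\begin{proof}
Expand each arc weight of $W+aJ$ and erase the arcs on which $a$ is chosen. If $k$ paths remain, they can be joined into a path in $k!$ ways and into a cycle in $(k-1)!$ ways. Hence
\begin{align*}
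\HP(W+aJ)&=\sum_I|I|!\,a^{|I|-1}\prod_{X\in I}\HP(W|_X),\\
\HC(W+aJ)&=\HC(W)+\sum_I(|I|-1)!\,a^{|I|}\prod_{X\in I}\HP(W|_X).
\end{align*}
For $W=-A$ and $a=1$, these are the identities of~\cite{Lys}. We take $W=M$, $a=1/n$, and use $\int_0^\infty e^{-ns}s^kds=k!/n^{k+1}$. For the permanent, note that a cover with $k$ paths extends to a permutation in $k!$ ways.
\end{proof}

\subsection{Gaussian integrals}
Let $M=\sum_j\sigma_ja_jb_j^T$ be a singular value decomposition with $\sigma_j>0$. The vectors $a_j,b_j$ are orthogonal to the all-ones vector. Let $g_j$ be independent complex variables with density $\pi^{-1}e^{-|g|^2}$, and put
\begin{equation}\label{eq:xy}
x=\sum_j\sqrt{\sigma_j}\,g_ja_j,\qquad y=\sum_j\sqrt{\sigma_j}\,\overline{g_j}\,b_j.
\end{equation}
Then $\sum_vx_v=\sum_vy_v=0$, $\E xy^T=M$ and $\E xx^T=\E yy^T=0$. The cancellation of cycles in the next lemma is the one behind the determinant--permanent formula of Goulden and Jackson~\cite{GJ}. The use of Gaussian vectors with zero sum in the estimate follows Han and Niles-Weed~\cite{HNW}.

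\begin{lemma}\label{lem:gauss}
For complex $s,z$ and $D_s=\diag\big((\sqrt s+x_v)(\sqrt s+y_v)\big)$, we have $\cZ(s,z)=\E\det(D_s-zM)$. If $|z|\leq2$ and $u\geq1-\gamma/2$, then
\begin{equation}\label{eq:crude}
|\cZ(s,z)|\leq u^n\exp\Big(\frac{n|s|}u-n+\frac{6n}{\gamma\sqrt d}\Big).
\end{equation}
\end{lemma}
\begin{proof}
We have $\det(D_s-zM)=\sum_X\det(-zM|_X)\prod_{v\notin X}(D_s)_{vv}$. The minor enumerates covers of $X$ by cycles, with a factor $-z^{|c|}$ for each cycle. By Wick's formula, the expectation of the product enumerates all covers of $[n]\setminus X$, with a factor $s$ for each path. This proves the identity.

Since $x$ and $y$ have zero sums and equal norms, $\sum_v|(D_s)_{vv}|\leq n|s|+\|x\|^2$. Hadamard's inequality and the inequality of arithmetic and geometric means give
\[
|\det(D_s-zM)|\leq\big(|s|+\|x\|^2/n+2d^{-1/2}\big)^n.
\]
Apply $a\leq ue^{a/u-1}$ to the bracket. Since $\sum\sigma_j\leq(n\sum\sigma_j^2)^{1/2}\leq n/\sqrt d$, we have $\E e^{\|x\|^2/u}=\prod_ju/(u-\sigma_j)\leq\exp(2n/(\gamma\sqrt d))$, and~\eqref{eq:crude} follows.
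\end{proof}

We call $\Omega=[1-1/\ell,1+1/\ell]$ the \emph{window}.

\begin{lemma}\label{lem:tails}
The term $\HC(M)$, and the part of each integral in Proposition~\ref{prop:identities} taken outside $\Omega$, are at most $\exp(-n-n/(5\ell^2))$ in absolute value.
\end{lemma}
\begin{proof}
For $|s|\leq u=1-1/\ell$, inequality~\eqref{eq:crude} gives
\[
e^{-n|s|}|\cZ(s,z)|\leq(ue^{-u})^ne^{6n/(\gamma\sqrt d)}.
\]
For real $s\geq1+1/\ell$, the same bound holds with $u=s$. At $u=1\pm1/\ell$ we have $ue^{-u}\leq e^{-1-1/(4\ell^2)}$, and for $u\geq1$ we have $\int_u^\infty(se^{-s})^nds\leq(ue^{-u})^{n-1}$.

Division by $s$ costs a factor $O(n)$. Indeed, $Z(0)=0$, so for $|s|\leq1/n$ the maximum principle applies to $Z(s)/s$. Next, $\partial_z\cZ(0,1)=-n\HC(M)$, so Cauchy's estimate on $|z-1|=1$ bounds $\HC(M)$. Finally, $\log n$ and $n/(\gamma\sqrt d)$ are negligible compared with $n/\ell^2$.
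\end{proof}

Inside the window, we absorb the quadratic part of the integrand into the measure. For $\varphi=(x,y)\in\mathbb C^{2n}$ and an $n\times n$ matrix $R$, we put $D=\diag((1+x_v)(1+y_v))$ and
\[
F_R(\varphi)=\det\big(D+R(D-\Id)\big)\prod_{i=1}^{2n}e^{-\varphi_i+\varphi_i^2/2}.
\]

\begin{lemma}\label{lem:tilt}
For $s\in\Omega$ there is a complex matrix $B$ such that $BB^T=G$, $\|B\|^2\leq2/\gamma$, $\|\re B\|^2\leq\frac12-\frac\gamma8$, the rows of $B$ have squared norm at most $4/(\gamma\sqrt d)$, and
\[
Z(s)=s^ne^{\Phi(s)}\E F_R(B\xi),\qquad Z^0(s)=s^n\det(\Id-N^TN)^{-1/2}\E F_0(B\xi),
\]
where $\xi$ is a standard real Gaussian vector.
\end{lemma}
\begin{proof}
Use~\eqref{eq:xy} with the singular values $\sigma_j\leq1-\gamma/2$ of $N$. Then $Z(s)=s^n\E\det(D-N)$ and $Z^0(s)=s^n\E\det D$. We have $D-N=(\Id-N)(D+R(D-\Id))$, $\sum\varphi_i=0$ and $\frac12\sum\varphi_i^2=\sum\sigma_j\re(g_j^2)$. Therefore
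\[
\det(D-N)=\det(\Id-N)\,F_R(\varphi)\,e^{-\sum\sigma_j\re(g_j^2)},\qquad\det D=F_0(\varphi)\,e^{-\sum\sigma_j\re(g_j^2)}.
\]
Multiplying the law of the $g_j$ by the last factor gives a Gaussian measure of total mass $\prod(1-\sigma_j^2)^{-1/2}$. After normalisation, the real and imaginary parts of $g_j$ are independent, with variances $1/(2+2\sigma_j)$ and $1/(2-2\sigma_j)$. So $\varphi=B\xi$, where $B$ has the orthogonal columns
\[
\sqrt{\frac{\sigma_j}{2+2\sigma_j}}\begin{pmatrix}a_j\\b_j\end{pmatrix},\qquad \sqrt{-1}\,\sqrt{\frac{\sigma_j}{2-2\sigma_j}}\begin{pmatrix}a_j\\-b_j\end{pmatrix}.
\]
This gives $BB^T=G$ and the two operator norm bounds. The row of $x_v$ has squared norm $\sum_j\sigma_ja_j(v)^2/(1-\sigma_j^2)$. By Cauchy--Schwarz, this is at most $2/\gamma$ times the norm of the $v$-th row of $N$. The row of $y_v$ is bounded in the same way.
\end{proof}

\section{Deformation of contours}\label{sec:contour}
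In this section, we evaluate $\E F_R(B\xi)$. Approximate changes of variables were used for real integrals of random matrix theory in~\cite{Shc,BFG}. Complex deformations are a familiar numerical remedy for oscillation in lattice field theory~\cite{ABBW}. We need a complex deformation with estimates that are uniform in the dimension.

Throughout the section, $q$ is larger than a suitable absolute constant, and
\[
r=q^{-6},\qquad\Delta=q^{-7}.
\]
For a holomorphic map $h$ on the polydisc $|\varphi|_\infty<\rho$, we write $\|h\|_\rho=\sup|h(\varphi)|_\infty$. Double primes denote Hessians.

\subsection{Flattening the integrand}
\begin{defi}
Let $G$ be a complex symmetric $2n\times2n$ matrix and $R$ a complex $n\times n$ matrix. The pair $(G,R)$ is $q$-small if all rows and columns of both matrices have $1$-norm at most $q$ and Euclidean norm at most $q^{-24}$.
\end{defi}

We fix such a pair. By Schur's test, $\|G\|,\|R\|\leq q$. On the polydisc of radius $6r$, the matrix $E=\Id-D^{-1}$ has norm $O(r)$, and $F_R=e^U$ with
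\begin{equation}\label{eq:U}
U(\varphi)=\sum_i\big(\log(1+\varphi_i)-\varphi_i+\varphi_i^2/2\big)+\log\det(\Id+RE).
\end{equation}
The partial derivatives of the sum are $\varphi_i^2/(1+\varphi_i)$. Those of the last term are bounded multiples of diagonal entries of $(\Id+RE)^{-1}R$, so they are $O(q^{-24})$. Thus $\|\nabla U\|_{6r}=O(q^{-12})$.

For a holomorphic function $\Psi$ with gradient $h$, we define
\[
\cT\Psi(\varphi)=U(\varphi+Gh)-\tfrac12h^TGh+\log\det(\Id+\Psi''G).
\]
The substitution $\varphi\mapsto\varphi+Gh$ will replace $F_R$ by $\exp(\cT\Psi-\varphi^Th)$. So we look for $\Psi$ that makes this exponent almost constant.

\begin{lemma}\label{lem:step}
Let $3r\leq\rho\leq5r$ and $\|\nabla\Psi\|_\rho\leq q^{-10}$. On the polydisc of radius $\rho-\Delta$, the function $\cT\Psi$ is holomorphic and $\|\Psi''\|\leq q^{-3}$. Moreover, $|\cT\Psi(0)|\leq n$ and $\|\nabla\cT\Psi\|_{\rho-\Delta}=O(q^{-12})$.
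\end{lemma}
\begin{proof}
Let $|\varphi|_\infty<\rho-\Delta$. By Cauchy's estimate, the derivative of a component $h_i$ in any direction $z$ with $|z|_\infty\leq1$ is at most $q^{-10}/\Delta=q^{-3}$. So the rows of $\Psi''$ have $1$-norm at most $q^{-3}$. As $\Psi''$ is symmetric, $\|\Psi''\|\leq q^{-3}$ as well. Hence $\Psi''G$ has operator norm at most $q^{-2}$, for both the Euclidean and the maximum norm. Also $|Gh|_\infty\leq q^{-9}<r$. Thus $\cT\Psi$ is defined, and each of its three terms is $O(nq^{-2})$. The gradient of the first two terms is
\[
(\Id+\Psi''G)\,\nabla U(\varphi+Gh)-\Psi''Gh,
\]
and its entries are $O(q^{-12})$.

The $i$-th partial derivative of the third term is $\tr(h_i''\widetilde G)$, where $\widetilde G=G(\Id+\Psi''G)^{-1}$ has rows of Euclidean norm at most $2q^{-24}$. Cauchy's estimate in two variables gives $|z^Th_i''z'|\leq4q^{-10}/\Delta^2=4q^4$ whenever $|z|_\infty,|z'|_\infty\leq1$. Hence $h_i''z'$ has $1$-norm at most $4q^4$ for every vector $z'$ of signs. We average over $z'$ and use Khintchine's inequality $\E|a^Tz'|\geq\|a\|/\sqrt3$, as in Littlewood's mixed norm inequality. It follows that the Euclidean norms of the rows of $h_i''$ sum to at most $4\sqrt3q^4$. Therefore $\tr(h_i''\widetilde G)=O(q^{-20})$.
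\end{proof}

Starting from $\Psi_0=0$, we put
\[
c_j=c_j(G,R)=\cT\Psi_j(0),\qquad\Psi_{j+1}(\varphi)=\int_0^1\big(\cT\Psi_j(u\varphi)-c_j\big)\frac{du}u.
\]
This recursion does not involve $q$, which only specifies the domains. The numbers $c_j$ are real when $G$ and $R$ are real.

\begin{lemma}\label{lem:iteration}
For $m\leq q$, the function $\Psi_m$ is defined on the polydisc of radius $3r$. There it satisfies $|\nabla\Psi_m|_\infty\leq q^{-10}$, $\|\Psi_m''\|\leq q^{-3}$ and
\[
|\cT\Psi_m-\varphi^T\nabla\Psi_m-c_m|\leq nq^{-m}.
\]
Moreover, $|c_m|\leq n$, and $c_m$ is holomorphic along holomorphic families of $q$-small pairs.
\end{lemma}
\begin{proof}
Put $\rho_j=5r-j\Delta$, so that $\rho_{m+1}\geq3r$. We have $\nabla\Psi_{j+1}(\varphi)=\int_0^1(\nabla\cT\Psi_j)(u\varphi)\,du$. By Lemma~\ref{lem:step} and induction, $\|\nabla\Psi_j\|_{\rho_j}\leq q^{-10}/2$ for $j\leq m+1$. The same induction gives holomorphic dependence on parameters.

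For $1\leq j\leq m$, let $e_j=\|\nabla\Psi_j-\nabla\Psi_{j-1}\|_{\rho_j}$, and define $e_{m+1}$ likewise. Lemma~\ref{lem:step} applies to $\Psi_{j-1}+\zeta(\Psi_j-\Psi_{j-1})$ for all complex $\zeta$ within distance $q^{-10}/(2e_j)$ of $[0,1]$. Cauchy's estimate in $\zeta$ gives $e_{j+1}=O(q^{-2}e_j)\leq e_j/q$. Hence $e_{m+1}\leq q^{-m}$. Finally, $\varphi^T\nabla\Psi_{m+1}=\cT\Psi_m-c_m$, so the expression to be bounded is $\varphi^T(\nabla\Psi_{m+1}-\nabla\Psi_m)$. Its absolute value is at most $6nrq^{-m}$.
\end{proof}

\subsection{Evaluation of the integral}
The deformation has been constructed only on a small polydisc. We extend it by truncating each coordinate. The extension is not holomorphic, but a contour need not be.

\begin{theorem}\label{thm:laplace}
Let $G=BB^T$, let $(G,R)$ be $q$-small, and let $\log n\leq q$. Suppose that $\|B\|^2\leq q$, $\|\re B\|^2\leq\frac12-\frac2q$, and the rows of $B$ have norm at most $q^{-12}$. If $m\leq q$ and $nq^{-m}\leq1$, then
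\[
\E F_R(B\xi)=e^{c_m(G,R)}\big(1+O(nq^{-m})\big).
\]
\end{theorem}
\begin{proof}
\emph{Step 1: the new contour.} The function $\Theta(\xi)=F_R(B\xi)e^{-\xi^T\xi/2}$ is a polynomial times the exponential of a quadratic polynomial. For real $\xi$ we have $\re(\xi^TB^TB\xi)\leq\|\xi\|^2/2$. So $\Theta$ has Gaussian decay, uniformly within any bounded distance of the real space. For a smooth bounded complex vector field $H$ with bounded derivative $H'$, we claim that
\begin{equation}\label{eq:shift}
\int\Theta(\xi+H(\xi))\det(\Id+H'(\xi))\,d\xi=\int\Theta(\xi)\,d\xi.
\end{equation}
Indeed, replace $H$ by $z_1\re H+z_2\operatorname{Im}H$. The left side is then entire in $(z_1,z_2)$, and for small real $z_1,z_2$ the equality is an ordinary change of variables.

Choose a smooth function $\chi\colon\mathbb R\to[-2r,2r]$ with $0\leq\chi'\leq1$ and $\chi(u)=u$ for $|u|\leq r$. Put $\varphi=B\xi$. Let $\psi$ be obtained by applying $\chi$ to the real and imaginary parts of each $\varphi_i$, so that $|\psi|_\infty<3r$. Write $h=\nabla\Psi_m(\psi)$, $\Psi''=\Psi_m''(\psi)$ and $\widehat B=\partial\psi/\partial\xi$. Formula~\eqref{eq:shift} with $H=B^Th$ gives $\E F_R(\varphi)=\E W$, where
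\[
W=F_R(\varphi+Gh)\,e^{-\varphi^Th-h^TGh/2}\det(\Id+B^T\Psi''\widehat B).
\]
We compare $W$ with
\[
W_0=F_R(\psi+Gh)\,e^{-\psi^Th-h^TGh/2}\det(\Id+B^T\Psi''B).
\]
The last determinant equals $\det(\Id+\Psi''G)$. By Lemma~\ref{lem:iteration}, $W_0=\exp(c_m+O(nq^{-m}))$ for every $\xi$. Let $S=\{i:|\varphi_i|>r\}$. If $S$ is empty, then $W=W_0$.

\emph{Step 2: large coordinates.} Define a Euclidean norm on $\mathbb C=\mathbb R^2$ by $|z|_*^2=(\re z)^2+q^{-2}|z|^2$. We show that
\begin{equation}\label{eq:large}
|W/W_0|\leq\exp\sum_{i\in S}|\varphi_i|_*^2.
\end{equation}
Put $Q=\sum_{i\in S}|\varphi_i|^2$, so that $|S|\leq q^{12}Q$ and $\sum_{i\in S}|\varphi_i|\leq q^6Q$. We compare the three factors separately. For the exponentials, $|(\varphi-\psi)^Th|\leq q^{-4}Q$.

For the Jacobians, note that $\widehat B-B$ has at most $|S|$ non-zero rows, each of norm at most $q^{-12}$. So $B^T\Psi''(\widehat B-B)$ has trace norm at most $q^{-5/2}Q$. Also $\|B^T\Psi''B\|\leq q^{-2}$. Since $|\det(\Id+X)|$ is at most the exponential of the trace norm of $X$, the ratio of the Jacobians is at most $\exp(2q^{-5/2}Q)$ in absolute value.

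It remains to compare $F_R$ at $z=\varphi+Gh$ and at $z'=\psi+Gh$. These points agree outside $S$, and $|z'|_\infty\leq4r$. Let $D,D'$ be the corresponding diagonal matrices. Put $\Lambda=DD'^{-1}$ and $X=D'+R(D'-\Id)$. Then $\|X^{-1}\|\leq2$ and
\[
X^{-1}\big(D+R(D-\Id)\big)=\Lambda+X^{-1}R(\Lambda-\Id).
\]
Write $\eta(u)=e^{-u+u^2/2}$. Hadamard's inequality for columns gives
\begin{equation}\label{eq:hadamard}
\Big|\frac{F_R(z)}{F_R(z')}\Big|\leq\prod_v\big(|\Lambda_{vv}|+2q^{-24}|\Lambda_{vv}-1|\big)\prod_{i\in S}\Big|\frac{\eta(z_i)}{\eta(z_i')}\Big|.
\end{equation}
For every complex $u$, we have
\[
|(1+u)\eta(u)|\leq e^{(\re u)^2},\qquad|\eta(u)|\leq2e^{(\re u)^2}.
\]
The first bound follows from $|1+u|^2\leq\exp(2\re u+|u|^2)$, and the second from $2|\re u|\leq1+(\re u)^2$. Also, $(1+z_i')\eta(z_i')=1+O(r^3)$ and $|\eta(z_i')|\geq\frac12$.

Let $S_v$ consist of those of the two coordinates of the vertex $v$ that lie in $S$. Then $\Lambda_{vv}=\prod_{i\in S_v}(1+z_i)/(1+z_i')$. If $S_v$ is empty, then $v$ contributes $1$ to~\eqref{eq:hadamard}. Otherwise, using $|\Lambda_{vv}-1|\leq|\Lambda_{vv}|+1$, we see that it contributes at most $(1+O(r^3))\exp\sum_{i\in S_v}(\re z_i)^2$. For $i\in S$ we have $|z_i-\varphi_i|\leq q^{-9}\leq q^{-3}|\varphi_i|$. So the right side of~\eqref{eq:hadamard} is at most $\exp(\sum_{i\in S}(\re\varphi_i)^2+O(q^{-3}Q))$. The three error terms sum to at most $q^{-2}Q$, which proves~\eqref{eq:large}.

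\emph{Step 3: Gaussian concentration.} Let
\[
Y(\xi)=\Big(\sum_i\big(|\varphi_i|_*-q^{-9}\big)_+^2\Big)^{1/2}.
\]
For $i\in S$ we have $|\varphi_i|_*\geq q^{-7}$, so $\sum_{i\in S}|\varphi_i|_*^2\leq(1+3q^{-2})Y^2$. We have $\Pr(|\varphi_i|>u)\leq4\exp(-q^{24}u^2/4)$ and $n\leq e^q$. Hence $\Pr(S\neq\varnothing)$ and $\E Y^2$ are both at most $e^{-q^5}$.

The square of the Lipschitz constant of $Y$ is at most $\|\re B\|^2+q^{-2}\|B\|^2\leq\frac12-\frac1q$. A $\kappa$-Lipschitz function of $\xi$ exceeds its mean by $u>0$ with probability at most $e^{-u^2/(2\kappa^2)}$, see~\cite[Th.~5.6]{BLM}. Thus
\[
\Pr(Y>\E Y+u)\leq e^{-(1+2/q)u^2}.
\]
Since $Y^2\leq(1+\frac1{2q})(Y-\E Y)_+^2+(1+2q)(\E Y)^2$, integration of this tail gives $\E e^{(1+1/q)Y^2}=O(q)$. By H\"older's inequality,
\[
\E\big[\mathbf 1_{S\neq\varnothing}\,|W/W_0|\big]\leq O(q)\Pr(S\neq\varnothing)^{1/(2q)}\leq e^{-q^3}\leq q^{-m}.
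\]
Together with Step 1, this proves the theorem.
\end{proof}

\section{Generating series of diagrams}\label{sec:diagrams}
In this section, we expand the constant $c_m$ as a sum over connected diagrams and complete the proof of the main theorem. The matrices $G$ and $R$ are again those of Lemma~\ref{lem:norms}.

\subsection{Diagrams}
\begin{defi}
A diagram of order $j$ consists of $j$ labelled directed edges, a type for each edge, and a partition of the $2j$ ends into blocks, called vertices. The type is $R$ or one of the four matrices $G^{ab}$ with $a,b\in\{x,y\}$. An edge of type $G^{ab}$ has its tail marked $a$ and its head marked $b$. Every vertex must be of one of two kinds.
\begin{itemize}
\item[(i)] It consists of $k\geq3$ marked ends with the same mark. Its weight is $-(k-1)!$.
\item[(ii)] It consists of one head and one tail of $R$-edges, $k_x$ ends marked $x$ and $k_y$ ends marked $y$, where $k_x+k_y\geq1$. Its weight is $k_x!\,k_y!$.
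\end{itemize}
\end{defi}

The $R$-edges of a diagram $\cD$ form disjoint cycles. Let $w(\cD)$ be the product of the vertex weights, a factor $-1$ for each such cycle, and a factor $\frac12$ for each $G$-edge. Let
\[
\val(\cD)=\sum_{f\colon\{\text{vertices}\}\to[n]}\ \prod_{\text{edges }e}\operatorname{type}(e)_{f(\text{tail }e),\,f(\text{head }e)},
\]
where $f$ need not be injective. We define
\[
\omega_j(s)=\frac1{j!}\sum_{\cD\text{ connected of order }j}w(\cD)\val(\cD).
\]
We write $\omega_j^0(s)$ for the same sum with $R$ replaced by $0$.

\begin{example}\label{ex:low}
Every vertex has degree at least three, so $\omega_1=0$. Next,
\[
\omega_2=-\frac34\sum_{i=1}^{2n}G_{ii}^2-\sum_vR_{vv}(G^{xx}+G^{xy}+G^{yy})_{vv}.
\]
A connected diagram of order three has one vertex, or is a \emph{dumbbell} (two loops joined by an edge), or consists of three parallel edges. The diagrams of the last kind contribute
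\[
\frac13\sum_{i,i'=1}^{2n}G_{ii'}^3-\frac12\sum_{u,v}R_{uv}R_{vu}\sum_{a,b}G^{ab}_{uv}.
\]
\end{example}

The next lemma is the usual Feynman expansion for our integrand.

\begin{lemma}\label{lem:wick}
For $s\in\Omega$, the function $\Xi(t)=\E F_{tR}(\sqrt tB\xi)$ is holomorphic near $t=0$, and there $\log\Xi(t)=\sum_j\omega_j(s)t^j$.
\end{lemma}
\begin{proof}
By Gaussian domination, $\Xi$ is holomorphic in $\sqrt t$ near zero, and it is even. By Wick's formula, its Taylor series is obtained by applying $\exp(\frac t2\sum G_{ii'}\partial_i\partial_{i'})$ to $F_{tR}(-\varphi)$ and setting $\varphi=0$. By~\eqref{eq:U},
\[
F_{tR}(-\varphi)=\exp\Big(-\sum_i\sum_{k\geq3}\frac{\varphi_i^k}k\Big)\sum_{p\geq0}\frac{t^p}{p!}\sum_{\pi\in\Sigma_p}\ \prod_{\text{cycles }c\text{ of }\pi}\big(-\tr(R\widetilde E)^{|c|}\big),
\]
where $\widetilde E=\diag\big(\sum_{k_x+k_y\geq1}x_v^{k_x}y_v^{k_y}\big)$. The permutation $\pi$ joins $p$ labelled $R$-edges into cycles, with one factor $\widetilde E$ at each junction. Each operator $\frac t2\sum G_{ii'}\partial_i\partial_{i'}$ is a $G$-edge. By the Leibniz and chain rules, its ends either act on a factor $\widetilde E$ or are grouped into blocks that act on the exponent. These two possibilities give the vertices of kinds (ii) and (i), with the stated weights.

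So the coefficient of $t^j/j!$ is the sum of $w(\cD)\val(\cD)$ over all diagrams of order $j$. This weight is multiplicative over components, and the exponential formula completes the proof.
\end{proof}

\begin{lemma}\label{lem:diagrams}
For $|s-1|\leq2/\ell$ we have $|\omega_j(s)|\leq(3j)^{4j}L^jnd^{-j/3-1}$. If $j\leq30d^{1/120}$, this is at most $nd^{-j/4-1}$. Moreover, $\omega_2$ and $\omega_3$ are $O(n/(\gamma^3d^2))$. The same bounds hold for $\omega_j^0$.
\end{lemma}
\begin{proof}
There are at most $5^j(2j)^{2j}$ diagrams, and $|w(\cD)|\leq(2j)!$. The product of these numbers is at most $(3j)^{4j}$. A connected diagram has $p\leq2j/3$ vertices. Choose a spanning tree, bound the other edges by $L/d$, and sum over the leaves successively. This gives
\[
|\val(\cD)|\leq nL^{p-1}(L/d)^{j-p+1}\leq L^jnd^{-j/3-1}.
\]
In the stated range of $j$, we have $(3j)^4L\leq d^{1/12}$.

For $j\leq3$ we use Lemma~\ref{lem:norms} directly. One-vertex diagrams need only the bound on entries. For a dumbbell, use this bound on the loops and the operator norm on the middle edge. For three parallel edges, use it on one edge and apply Cauchy--Schwarz to the other two.
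\end{proof}

\subsection{Expansion for Hamiltonian paths and cycles}
\begin{theorem}\label{thm:main}
Let $P$ be a $(d,\gamma)$-expander and let $1\leq k\leq d^{1/120}$. Then
\begin{align*}
\HC(P)&=e^{O(nd^{-k/4})}\int_\Omega e^{-ns}s^{n-1}\exp\Big(\Phi(s)+\sum_{j\leq k}\omega_j(s)\Big)ds,\\
\HP(P)&=e^{O(nd^{-k/4})}\,n^2\int_\Omega e^{-ns}s^n\exp\Big(\Phi(s)+\sum_{j\leq k}\omega_j(s)\Big)ds,\\
\per P&=e^{O(nd^{-k/4})}\,n\int_\Omega\frac{e^{-ns}s^n}{\sqrt{\det(\Id-N^TN)}}\exp\Big(\sum_{j\leq k}\omega_j^0(s)\Big)ds.
\end{align*}
\end{theorem}
\begin{proof}
Fix $s\in\Omega$, and put $q=d^{1/60}$ and $m=\lfloor q\rfloor$. Since $\log n\leq L\leq\sqrt q$, we have $nq^{-m}\leq e^{-q}$. The pair $(tG,tR)$ is $q$-small for all complex $t$ with $|t|\leq\sqrt q$. By Lemma~\ref{lem:iteration}, the function $c(t)=c_m(tG,tR)$ is holomorphic for $|t|<\sqrt q$ and bounded by $n$. So its $j$-th Taylor coefficient is at most $nq^{-j/2}$ in absolute value.

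Let us identify the first coefficients. For $0<t\leq1$, Lemma~\ref{lem:tilt} shows that $\sqrt tB$ and $tR$ satisfy the hypotheses of Theorem~\ref{thm:laplace}, with $qt^{-1/24}$ in place of $q$ and with the same $m$. As the definition of $c_m$ does not involve $q$, we get
\begin{equation}\label{eq:scaling}
\Xi(t)=e^{c(t)}\big(1+O(nq^{-m}t^{m/24})\big).
\end{equation}
Let $t$ tend to zero. By Lemma~\ref{lem:wick}, the $j$-th coefficient of $c(t)$ is $\omega_j(s)$ for all $j<m/24$. This includes all $j\leq30k$.

Now put $t=1$ in~\eqref{eq:scaling}. Both $c(1)$ and $\Xi(1)=Z(s)s^{-n}e^{-\Phi(s)}$ are real, so $\Xi(1)>0$. By Lemma~\ref{lem:diagrams},
\[
\log\Xi(1)=\sum_{j\leq30k}\omega_j(s)+O(nq^{-15k})=\sum_{j\leq k}\omega_j(s)+O(nd^{-k/4}).
\]
This evaluates $Z(s)$ uniformly on $\Omega$. The same argument with $R=0$ evaluates $Z^0(s)$.

It remains to discard the rest of the integrals in Proposition~\ref{prop:identities}. Taking $k=4$, we see that $Z(s)$ and $Z^0(s)$ are $s^n\exp O(n/(\gamma d))$ on $\Omega$. So each integral over $\Omega$ is at least $\exp(-n-n/(10\ell^2))$. By Lemma~\ref{lem:tails}, the remaining terms change the answer by a factor $1+O(e^{-n/(10\ell^2)})$. Finally, $e^{-n/(10\ell^2)}\leq e^{-\sqrt n}\leq d^{-k/4}$.
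\end{proof}

\begin{remark}
Multiplying a row or a column by a scalar multiplies both $\HC$ and $\per$ by that scalar. So the formulas for these two quantities also apply to every irregular or weighted digraph whose doubly stochastic scaling is a $(d,\gamma)$-expander.
\end{remark}

\section{Counting formulas and algorithms}\label{sec:applications}
In this section, we evaluate the first terms of the expansion and apply them to particular graphs. We then show how to compute the whole expansion efficiently.

\subsection{The spectral formula}
\begin{theorem}\label{thm:spectral}
Let $P$ be a $(d,\gamma)$-expander. Up to factors $\exp O(n/(\gamma^3d^2))$, the numbers $\HC(P)$, $\HP(P)$ and $\per P$ are equal, respectively, to
\[
\frac{(n-1)!}{n^n}\frac{\det(\Id-M)}{\sqrt{\det(\Id-M^TM)}},\qquad
\frac{n!}{n^{n-1}}\frac{\det(\Id-M)}{\sqrt{\det(\Id-M^TM)}},\qquad
\frac{n!}{n^n\sqrt{\det(\Id-M^TM)}}.
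\]
In particular, formula~\eqref{eq:intro} holds.
\end{theorem}
\begin{proof}
Take $k=8$ in Theorem~\ref{thm:main}. By Lemma~\ref{lem:diagrams}, all the $\omega_j$ can be absorbed into the error. The integral of $e^{-ns}s^{n-1}$ over $\Omega$ is $(n-1)!\,n^{-n}(1+O(e^{-\sqrt n}))$.

Let $s$ be random with density proportional to this function on $\Omega$, and put $u=\sqrt n(s-1)$. Then $u$ has density $O(e^{-u^2/4})$ and mean $O(n^{-1/2})$. In particular, $\E e^{\alpha(u-\E u)}\leq e^{O(\alpha^2)}$ for real $\alpha$, and $\E e^{\beta u^2}=1+O(\beta)$ for $0\leq\beta\leq\frac18$. By Lemma~\ref{lem:norms},
\[
|\Phi(s)-\Phi(1)-\alpha u|\leq\beta u^2,\qquad\alpha=\frac{\Phi'(1)}{\sqrt n}=O\Big(\frac{\sqrt n}{\gamma d}\Big),\qquad\beta=O\Big(\frac1{\gamma^2d}\Big).
\]
Jensen's inequality from below and Cauchy--Schwarz from above give
\begin{equation}\label{eq:gamma}
\log\E e^{\Phi(s)-\Phi(1)}=O(\alpha^2+|\alpha|n^{-1/2}+\beta).
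\end{equation}
Since $d\leq n$, this is $O(n/(\gamma^2d^2))$. The other two integrals are treated in the same way, with $s^n$ in place of $s^{n-1}$. For an undirected graph, $M$ is symmetric with eigenvalues $0,\lambda_2/d,\dots,\lambda_n/d$, which gives~\eqref{eq:intro}.
\end{proof}

Let $\tau(\Gamma)$ be the number of spanning trees oriented towards a fixed root. By the matrix-tree theorem, $\det(\Id-M)=n\tau(\Gamma)/d^{n-1}$. This gives the following relation between cycles and trees.

\begin{cor}
If $A/d$ is a $(d,\gamma)$-expander, then a uniformly random permutation supported on the arcs of $\Gamma$ is a Hamiltonian cycle with probability
\[
\frac{\tau(\Gamma)}{d^{n-1}}\exp O\Big(\frac n{\gamma^3d^2}\Big).
\]
\end{cor}

\begin{example}
Consider the complete multipartite graph $\mathsf K_{(m^k)}$ with $k\geq3$ parts of size $m$. Its non-zero eigenvalues are $d=(k-1)m$ and $-m$, the latter with multiplicity $k-1$. So the numbers encoded by the generating function of~\cite{Lys} satisfy
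\[
\HC(\mathsf K_{(m^k)})=(n-1)!\Big(1-\frac1k\Big)^n\Big(\frac k{k-2}\Big)^{(k-1)/2}\big(1+O(1/n)\big),
\]
uniformly in $k$ and $m$.
\end{example}

The next term of the expansion shows that the order of the error in~\eqref{eq:intro} cannot be improved.

\begin{cor}\label{cor:sixth}
Consider a sequence of simple $d$-regular graphs with $(2\log n)^{C_0}\leq d=o(n)$ and $\max_{i\geq2}|\lambda_i|=o(d)$. Then the last factor in~\eqref{eq:intro} equals $\exp\big((\frac16+o(1))\,n/d^2\big)$.
\end{cor}
\begin{proof}
Take $\gamma=\frac12$ and $k=9$. The error in Theorem~\ref{thm:main} and the terms $\omega_4,\dots,\omega_9$ are $o(n/d^2)$. We have $\|M\|=o(1)$, $M_{vv}=-1/n$ and $(M^2)_{vv}\sim1/d$. Hence, uniformly on $\Omega$,
\[
G^{xx}_{vv}=G^{yy}_{vv}\sim-1/d,\qquad G^{xy}_{vv}=o(1/d),\qquad R_{vv}\sim1/d.
\]
By Example~\ref{ex:low}, $\omega_2\sim(-\frac32+2)\,n/d^2$.

In $\omega_3$, the one-vertex diagrams are $O(n/d^3)$, and the dumbbells are $o(n/d^2)$ because $\|G\|=o(1)$. The matrix $M$ has Frobenius norm at most $\sqrt{n/d}$, while $G^{xx}$, $G^{yy}$, $G^{xy}-M$ and $R-M$ have Frobenius norm $o(\sqrt{n/d})$. All their entries are $O(1/d)$, and $\sum M_{uv}^3\sim n/d^2$. Hence $\omega_3\sim(\frac23-1)\,n/d^2$.

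Finally, $\Phi'(1)=\sum_{j\text{ odd}}\tr M^j=o(n/d)$, so the right side of~\eqref{eq:gamma} is $o(n/d^2)$.
\end{proof}

The constant $\frac16$ agrees with the growth rate of the expected number of Hamiltonian cycles in a random $d$-regular graph~\cite{FJMRW}, which is $(d-1)(1-2/d)^{d/2-1}=\frac de\exp\big(\frac1{6d^2}+O(d^{-3})\big)$.

\subsection{Approximate counting}
We assume that the entries of $P$ are rational, and we omit polynomial dependence on their length.

\begin{theorem}\label{thm:algorithm}
Let $P$ be a $(d,\gamma)$-expander, and let $\exp(-d^{1/120})\leq\varepsilon<1$. Each of $\HC(P)$, $\HP(P)$ and $\per P$ can be computed with relative error $\varepsilon$
\begin{itemize}
\item[(i)] deterministically, in time $(n/\varepsilon)^{O(\log n/\log d)}$;
\item[(ii)] with probability at least $3/4$, in time $(n/\varepsilon)^{O(1)}$.
\end{itemize}
\end{theorem}
\begin{proof}
Take $k=\lceil4\log(Cn/\varepsilon)/\log d\rceil$ for a large absolute constant $C$. Then $k\leq d^{1/120}$, and the error in the exponent in Theorem~\ref{thm:main} is at most $\varepsilon/10$. By Lemmas~\ref{lem:norms} and~\ref{lem:diagrams} and Cauchy's estimate, the logarithm of each integrand has derivative $O(n)$ on $\Omega$. So a Riemann sum with $O(n/\varepsilon)$ points has relative error at most $\varepsilon/10$. At each point, $G$, $R$ and the determinants are computed in polynomial time. It remains to find each $\omega_j(s)$ with additive error $\varepsilon/(10k)$.

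Direct summation takes $(kn)^{O(k)}$ operations, which proves (i).

For (ii), we construct a bounded unbiased estimator. Choose uniformly the types of the $j$ edges and a map from the set of $2j$ ends to itself. Return zero unless the fibres of this map are the vertices of a connected diagram $\cD$ and each end is sent to the first end of its fibre. Each connected diagram is then selected with probability $5^{-j}(2j)^{-2j}$.

Suppose that $\cD$ has $p$ vertices, and fix a rooted spanning tree in it. Send the root to a uniform element of $[n]$. Given the image of a parent, send its child to $v$ with probability $|a_v|/L$, where $a_v$ is the matrix entry that the tree edge would then contribute. With the remaining probability, return zero. If all vertices have been placed, return
\[
\frac{5^j(2j)^{2j}\,w(\cD)}{j!}\,nL^{p-1}
\]
multiplied by the signs of the entries on the tree edges and by the entries on the other edges.

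The expectation of the output is $\omega_j(s)$. By the computation in Lemma~\ref{lem:diagrams}, its absolute value is at most $n$. By Hoeffding's inequality, averages of $O((nk/\varepsilon)^2\log(nk/\varepsilon))$ samples give all the required values simultaneously with probability at least $3/4$.
\end{proof}

For permanents, part (ii) is known for all non-negative matrices~\cite{JSV}.

The lower bound on the degree enters the proof for two reasons. The rows of $G$ can have $1$-norm of order $\log n$, and Theorem~\ref{thm:laplace} takes a union bound over all coordinates. Hamiltonian cycles are known to exist as soon as $d/\lambda$ exceeds an absolute constant~\cite{DMMPS}, which leads to the following problem.

\begin{question*}
Is there a constant $C$ such that $\HC(\Gamma)$ can be approximated in polynomial time for all $d$-regular graphs whose non-trivial eigenvalues are at most $d/C$ in absolute value, including those of bounded degree?
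\end{question*}

\begin{thebibliography}{DMMPS}
\bibitem[ABBW]{ABBW} A.~Alexandru, G.~Ba\c sar, P.~Bedaque, N.~Warrington, \emph{Complex paths around the sign problem}, Rev. Mod. Phys. 94 (2022), 015006.
\bibitem[BFG]{BFG} F.~Bekerman, A.~Figalli, A.~Guionnet, \emph{Transport maps for $\beta$-matrix models and universality}, Comm. Math. Phys. 338 (2015), 589--619.
\bibitem[BLM]{BLM} S.~Boucheron, G.~Lugosi, P.~Massart, \emph{Concentration inequalities}, Oxford University Press, 2013.
\bibitem[CK]{CK} B.~Cuckler, J.~Kahn, \emph{Hamiltonian cycles in Dirac graphs}, Combinatorica 29 (2009), 299--326.
\bibitem[DFJ]{DFJ} M.~Dyer, A.~Frieze, M.~Jerrum, \emph{Approximately counting Hamilton paths and cycles in dense graphs}, SIAM J. Comput. 27 (1998), 1262--1272.
\bibitem[DMMPS]{DMMPS} N.~Dragani\'c, R.~Montgomery, D.~Munh\'a Correia, A.~Pokrovskiy, B.~Sudakov, \emph{Hamiltonicity of expanders: optimal bounds and applications}, arXiv:2402.06603.
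\bibitem[DW]{DW} A.~Divoux, S.~Wang, \emph{The maximum number of Hamiltonian cycles in tournaments}, arXiv:2610.23755.
\bibitem[FJMRW]{FJMRW} A.~Frieze, M.~Jerrum, M.~Molloy, R.~Robinson, N.~Wormald, \emph{Generating and counting Hamilton cycles in random regular graphs}, J. Algorithms 21 (1996), 176--198.
\bibitem[FKS]{FKS} A.~Ferber, M.~Krivelevich, B.~Sudakov, \emph{Counting and packing Hamilton cycles in dense graphs and oriented graphs}, arXiv:1212.4667.
\bibitem[GJ]{GJ} I.~Goulden, D.~Jackson, \emph{The enumeration of directed closed Euler trails and directed Hamiltonian circuits by Lagrangian methods}, European J. Combin. 2 (1981), 131--135.
\bibitem[Hig]{Hig} S.~Higuchi, \emph{Field theoretic approach to the counting problem of Hamiltonian cycles of graphs}, Phys. Rev. E 58 (1998), 128--132.
\bibitem[HNW]{HNW} Y.~Han, J.~Niles-Weed, \emph{Approximate independence of permutation mixtures}, arXiv:2408.09341.
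\bibitem[IMZ]{IMZ} M.~Isaev, B.~McKay, R.-R.~Zhang, \emph{Cumulant expansion for counting Eulerian orientations}, arXiv:2309.15473.
\bibitem[Jan]{Jan} S.~Janson, \emph{The numbers of spanning trees, Hamilton cycles and perfect matchings in a random graph}, Combin. Probab. Comput. 3 (1994), 97--126.
\bibitem[JSV]{JSV} M.~Jerrum, A.~Sinclair, E.~Vigoda, \emph{A polynomial-time approximation algorithm for the permanent of a matrix with nonnegative entries}, J. ACM 51 (2004), 671--697.
\bibitem[Kri]{Kri} M.~Krivelevich, \emph{On the number of Hamilton cycles in pseudo-random graphs}, arXiv:1111.6261.
\bibitem[Lys]{Lys} D.~Lyskov, \emph{Operadic structure on Hamiltonian paths and cycles}, arXiv:2406.06931.
\bibitem[McC]{McC} P.~McCullagh, \emph{An asymptotic approximation for the permanent of a doubly stochastic matrix}, arXiv:1205.5723.
\bibitem[OID]{OID} H.~Orland, C.~Itzykson, C.~de Dominicis, \emph{An evaluation of the number of Hamiltonian paths}, J. Physique Lett. 46 (1985), L353--L357.
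\bibitem[Shc]{Shc} M.~Shcherbina, \emph{Change of variables as a method to study general $\beta$-models: bulk universality}, J. Math. Phys. 55 (2014), 043504.
\end{thebibliography}
\end{document}
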